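\documentclass[a4paper]{article}

\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage{hyperref}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremIntro}{Main Theorem}
\newtheorem*{corollaryIntro}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\D}{\mathcal{D}}
\newcommand{\CS}{\mathcal{CS}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\del}{\partial}

\title{On the contact mapping class group\\ of closed hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every tight contact structure on a closed hyperbolic $3$-manifold
has a finitely generated contact mapping class group, provided the manifold
contains an embedded quasi-Fuchsian surface or is a long enough Dehn filling of
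a one-cusped manifold. The first condition holds in a finite cover of any closed
hyperbolic $3$-manifold. The main step replaces an arbitrary discretized isotopy
by one whose complexity is bounded independently of the isotopy.
\end{abstract}

This paper deals with the contact mapping class group $\pi_0\D(V;\xi)$ of a
closed tight contact $3$-manifold. Here $\D(V;\xi)$ is the group of
diffeomorphisms which preserve the cooriented contact structure $\xi$. Giroux
and Massot computed this group for Legendrian circle bundles \cite{GM}. It is
also known for the sphere \cite{Eli}, for $S^1\times S^2$ \cite{DG10} and for
the standard structures on lens spaces \cite{Min}. See \cite{EM, FMP, FM} for
higher homotopy groups and for connected sums. The usual method is to cut the
manifold along surfaces whose dividing sets can be kept fixed during an isotopy.
The examples of \cite[Section~3]{GM} show that such control can fail even for
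tori.

We consider hyperbolic manifolds, where no such surfaces are known in general
and tight contact structures have no explicit classification. If $V$ is closed
and hyperbolic, its diffeomorphism group has finitely many components, all
contractible \cite{Gab}. Let $\CS(V)$ be the space of contact structures. By the
Gray fibration \cite[Lemma~1.1]{GM}, the group $\pi_1(\CS(V),\xi)$ is then the
kernel of $\pi_0\D(V;\xi)\to\pi_0\D(V)$, a subgroup of finite index. Colin,
Giroux and Honda proved that $\CS(V)$ has finitely many tight components
\cite{CGH}. We prove a finiteness theorem for the fundamental groups of these
components, with no assumption on $\xi$ beyond tightness.

\begin{theoremIntro}[Section~\ref{sec:examples}]
Let $V$ be a closed oriented hyperbolic $3$-manifold of one of the following
kinds.
\begin{itemize}
\item[(a)] $V$ contains a closed connected orientable incompressible surface
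which is neither a fiber nor a semi-fiber, that is, an embedded quasi-Fuchsian
surface.
\item[(b)] $V$ is a Dehn filling of a one-cusped hyperbolic manifold $E$, with
slope outside a finite set which depends only on $E$.
\end{itemize}
Then, for every tight contact structure $\xi$ on $V$, the groups
$\pi_0\D(V;\xi)$ and $\pi_1(\CS(V),\xi)$ are finitely generated.
\end{theoremIntro}

Case (a) covers every Haken hyperbolic manifold which is not a surface bundle or
semi-bundle. It also covers every hyperbolic manifold with $b_1\ge2$, since such
a manifold has a non-fibered homology class \cite{Thu86}. Agol's theorem
\cite{Ago} therefore gives the following.

\begin{corollaryIntro}
Every closed hyperbolic $3$-manifold has a finite cover $V$ such that all tight
contact structures, on $V$ and on its finite covers, have finitely generated
contact mapping class groups.
\end{corollaryIntro}

We expect the conclusion to hold for all closed hyperbolic $3$-manifolds, but we
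have not proved this. For all of them, Theorem~\ref{thm:criterion} shows that
finite generation is equivalent to a bound on the number of stabilizations
needed to compare one Legendrian knot with its images. We say nothing about
finite presentation.

In Section~\ref{sec:skeleta} we follow a Legendrian $1$-skeleton along an
isotopy. When its twisting is locally maximal, either the isotopy can be
rerouted below this maximum, or the twisting is accounted for by tori. In
Section~\ref{sec:links} we deduce a uniform stabilization bound for links which
these tori cannot cross. Section~\ref{sec:hyperbolic} treats the complement of a
hyperbolic knot, where only peripheral tori occur, and
Section~\ref{sec:examples} constructs the links.

Several ideas are borrowed. The discretization of isotopies is due to Colin
\cite{Col}, and its formulation in terms of states to Honda \cite{Hon02}. The
appearance of tori is the central observation of \cite{CGH}.
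Proposition~\ref{prop:tori} is a version of it for skeleta which need not be
minimal, since those met along an isotopy are not. Commutation of stabilizations
is also at the heart of the work of Dynnikov and Prasolov on Legendrian knots in
$S^3$ \cite{DP}.

\section{Legendrian skeleta in tight contact manifolds}\label{sec:skeleta}

From now on $(V,\xi)$ is closed and tight. We use freely the theory of convex
surfaces and bypasses \cite{Gir91, Hon00}. We also use the following standard
fact: a group is finitely generated if it acts on a connected graph with
finitely many orbits of vertices and edges, and with finitely generated vertex
stabilizers.

\subsection{States and moves}

\begin{lemma}\label{lem:handlebody}
Let $(H,\xi)$ be a tight handlebody with convex boundary. Fix disjoint
Legendrian curves on $\del H$, each meeting the dividing set, which bound disks
cutting $H$ into balls.
\begin{itemize}
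\item[(a)] Any two systems of convex disks with this boundary are related by
convex isotopies and by moves which push one disk across a bypass disjoint from
the others.
\item[(b)] Up to isotopy, only finitely many tight contact structures agree with
$\xi$ along $\del H$.
\item[(c)] The group $\pi_0\D(H,\del H;\xi)$ is finitely generated.
\end{itemize}
\end{lemma}

\begin{proof}
Statements (a) and (b) come from the proof of the handlebody gluing theorem in
\cite{Hon02}. That proof is written for a single ball, but the discretization
argument does not use this.

The group in (c) acts on the connected graph described in (a). By uniqueness of
tight structures on the ball \cite{Eli}, the orbit of a vertex is determined by
the dividing sets, and the orbit of an edge by these sets and an attaching arc.
So there are finitely many orbits. A contactomorphism which fixes a vertex is
contact isotopic to one which is the identity near the disks
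\cite[Lemma~1.2 and Proposition~1.4]{GM}. It is then trivial, because the tight
ball has trivial contact mapping class group \cite{Eli}.
\end{proof}

A \emph{skeleton} of $V$ is a decomposition of $V$ into a compact
$3$-dimensional submanifold $V_0$ and handles of index $1$, $2$ and $3$. We call
the $1$-handles \emph{tubes} and the $3$-handles \emph{balls}. The cores of the
$1$- and $2$-handles are the \emph{edges} and the \emph{faces}. We write a tube
as $D^2\times[0,l]$, with coordinates $(x,y,\theta)$, and call $\theta$ the
\emph{height}. Faces run over tubes along vertical lines, and we extend them
radially to the edges. These passages are the \emph{sides} of a face. They cut
the lateral boundary of each tube into \emph{wedges}.

Each tube carries the model structure
\[ \ker(\cos\theta\,dx-\sin\theta\,dy). \]
A skeleton comes with a contact structure on $V_0$ and with numbers
$l_e\in(0,2\pi]$, one for each edge. For any family $t=(t_e)$ of nonnegative
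integers, tubes of lengths $l_e+2\pi t_e$ must glue to $V_0$ and give a contact
structure $\eta_t$ on the union $N$ of $V_0$ and the tubes. We require $\del N$
to be convex, and the boundary of each face to be a Legendrian curve which meets
the dividing set.

A \emph{graph} of size $t$ is a diffeomorphism $f$ of $V$ such that
$f^*\xi=\eta_t$ on $N$. A \emph{state} is a graph for which the faces are
convex. Both are considered up to isotopies which preserve these conditions. The
group $\pi_0\D(V;\xi)$ acts on them, and we usually identify the skeleton with
its image under $f$. A graph is \emph{lower} than another if its size is
different and is not larger in any coordinate. We shall use three facts.

\begin{itemize}
\item[(F1)] Any two states of a graph are joined by \emph{flips}, which push a
face across a bypass contained in a ball. This is
Lemma~\ref{lem:handlebody}(a).

\item[(F2)] Stabilizing an edge $e$ adds $1$ to $t_e$. Two graphs which are
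smoothly isotopic relative to $V_0$ have a common iterated stabilization. This
is the theorem of Fuchs and Tabachnikov \cite{FT, DG09}, whose proof is local
and applies to arcs with fixed ends.

\item[(F3)] A \emph{shortcut} of a graph $G$ is a half-disk $\Delta$ outside
$V_0$ which meets the edges only along its \emph{base} $I$, a segment of an
edge. Its boundary $I\cup\beta$ is Legendrian and, relative to $\Delta$, the
contact planes make no turn along $\beta$ and $k\ge1$ negative turns along $I$.
Replacing $I$ by $\beta$ gives a graph $G_\Delta$, and $G$ is a $k$-fold
stabilization of $G_\Delta$. To see this, make $\Delta$ convex and push $I$
across innermost dividing arcs.
\end{itemize}

Fix a state. After rounding, the boundary of each ball has a connected dividing
curve $\Gamma$. An \emph{attaching arc} on this sphere meets $\Gamma$ at its two
ends and at one interior point. It is \emph{trivial} if a bypass attached along
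it from the inside leaves $\Gamma$ connected. Such a bypass exists in the ball
exactly when the arc is trivial \cite{Hon02}, and it is then unique up to
contact isotopy.

A \emph{site} is a trivial attaching arc which is a vertical segment of a wedge.
The bypass at a site $\tau$, extended radially, is a shortcut and gives a graph
$G_\tau$. A \emph{reduction} goes from the given state to any state of $G_\tau$.
If $G$ is a stabilization of $G'$, then some state of $G$ has a site $\tau$ with
$G_\tau=G'$, since faces can be chosen to miss a given bypass. So the states of
$G$ are joined to those of $G'$ by flips and one reduction.

A \emph{fold} is a dividing arc of a face with both ends on the same side. A
Legendrian arc parallel to a fold bounds a shortcut, unless the fold is next to
an end of the tube. For an innermost fold this shortcut is a bypass, and pushing
it off the face gives a site.

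\subsection{Sites on a sphere}

We first look at the model structure on $\mathbb{R}^3$. The vertical surface
over a plane curve is convex. Along each of its dividing curves, the height
varies as the tangent angle of the plane curve, up to a universal sign. It
follows that the height of $\Gamma$ changes by $\pi-\alpha$ when it goes from
one side to the next across a wedge of angle $\alpha$. This change is measured
in a vertical direction which is determined by the direction of travel and the
orientation of the sphere. We call it the \emph{positive direction}.

Around the prism over a convex polygon, the dividing set is a double helix which
advances by $2\pi$ in the positive direction at each turn. This helix has no
site. Indeed the prism embeds in a tight $3$-torus, where the vertical circles
have maximal twisting \cite{Kan}.

Now consider any sphere with a connected dividing curve $\Gamma$, bounding disks
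$R_+$ and $R_-$. Write $p,m,q$ for the points of an attaching arc, so that the
chord $pm$ lies in $R_+$ and the chord $mq$ lies in $R_-$. We orient $\Gamma$ so
that the trivial arcs are those for which $p,m,q$ are in cyclic order. These
points cut $\Gamma$ into three \emph{blocks}. Removing the bypass from the ball
reconnects the blocks in the opposite cyclic order, and preserves the
orientation of each.

Hence a second trivial arc $(p',m',q')$, disjoint from the first, remains
trivial unless its points lie in three different blocks. If it remains trivial,
the two bypasses can be chosen disjoint. If not, disjointness of the chords
forces the cyclic order
\[ p,\ q',\ m,\ p',\ q,\ m'. \]
We say that two trivial arcs \emph{conflict} when their six points are distinct
and in this order. Two sites are \emph{independent} if they do not conflict and
their bases are disjoint. The graphs $G_\tau$ and $G_{\tau'}$ then have a common
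destabilization.

\begin{lemma}\label{lem:sphere}
Let $J$ be a vertical segment of a wedge, crossing $\Gamma$ at $x_1,\dots,x_r$.
\begin{itemize}
\item[(a)] If $J$ contains no site, then $\Gamma$ visits these points in the
order $x_1,x_3,x_5,\dots,x_6,x_4,x_2$. The pair $(\Gamma,J)$ is homeomorphic to
that of the model double helix, by a map preserving the orientation of the
sphere.
\item[(b)] Let $\tau,\tau'$ be consecutive sites of $J$. Then they do not
conflict, and no trivial arc disjoint from $J$ conflicts with both.
\end{itemize}
\end{lemma}

\begin{proof}
Exchanging $R_+$ and $R_-$ if necessary, we assume that $x_1x_2$ lies in $R_+$.
Then $(x_i,x_{i+1},x_{i+2})$ is a site if and only if it is in cyclic order for
$i$ odd, and in reverse order for $i$ even.

(a) The point $x_3$ lies in the interval $(x_1,x_2)$ of $\Gamma$. So does $x_4$,
because the chords $x_1x_2$ and $x_3x_4$ are disjoint. As the second triple is
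not a site, $x_4$ lies between $x_3$ and $x_2$. By induction each point lies
between the two preceding ones. This determines the configuration, and the model
is one instance of it.

(b) Renumber so that $\tau=(x_1,x_2,x_3)$ and $\tau'=(x_j,x_{j+1},x_{j+2})$.
Suppose that $j\ge3$. The argument of (a) shows that $x_4$ lies in $(x_3,x_1)$,
and that $x_3,\dots,x_{j+1}$ lie in $[x_3,x_4]$. So, for every $j$, the site
$\tau'$ shares a point with $\tau$ or has two points in one block of $\tau$.
There is no conflict.

Let $\sigma=(p,m,q)$ conflict with $\tau$. Then $x_3$ lies in the block $(p,m)$
and $x_1$ does not. The point $x_4$ also lies in this block, because the chord
$x_3x_4$ misses $pm$. If $j\ge3$, the block contains all of $[x_3,x_4]$. In
every case it contains two points of $\tau'$.
\end{proof}

\subsection{Rerouting a path}

\begin{proposition}\label{prop:peak}
For each skeleton there is a constant $C$ with the following property. Let $x$
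be a state with more than $C$ sites or more than $C$ folds. Let $y_1,y_2$ be
obtained from $x$ by a flip or a reduction. Then $y_1$ and $y_2$ are joined by a
path of flips, reductions and inverse reductions whose interior vertices are all
lower than $x$.
\end{proposition}

\begin{proof}
Let $G$ be the graph of $x$. Suppose first that $x$ has many sites, so that some
vertical segment $J$ contains many of them. To each $y_i$ we attach a site
$\rho_i$. If $y_i$ comes from a reduction, we take its site. If it comes from a
flip, Lemma~\ref{lem:sphere}(b) gives a site $\rho_i$ of $J$ whose bypass misses
that of the flip. Then $y_i$ has a reduction to $G_{\rho_i}$. It is now enough
to join $\rho_1$ to $\rho_2$ by a chain of sites in which neighbors are
independent.

Take a long sequence of consecutive sites of $J$, away from the bases of
$\rho_1$ and $\rho_2$. Let $A_i$ be the set of those which are independent of
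$\rho_i$. It contains one of any two consecutive sites. Assume that there is no
chain. Then $A_1$ and $A_2$ are disjoint, so they alternate. Moreover a site of
$A_1$ and a site of $A_2$ conflict as soon as their bases are disjoint.

Choose three pairs of consecutive sites $(\sigma_k,\tau_k)\in A_1\times A_2$,
and one more site $\tau_0\in A_2$, all far from each other. Each $\sigma_k$
conflicts with $\tau_0$. So their three points $p$ lie in one block of $\tau_0$,
their points $m$ in a second one, and their points $q$ in the third. Their
chords are disjoint, so one of them, say $\sigma_2$, has each of its points
between the corresponding points of $\sigma_1$ and $\sigma_3$. The site $\tau_2$
conflicts with $\sigma_1$ and $\sigma_3$, hence with $\sigma_2$. This
contradicts Lemma~\ref{lem:sphere}(b).

Suppose now that $x$ has boundedly many sites and many folds. There are
boundedly many innermost folds, hence a long chain of nested ones. Choose one of
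them which misses the attaching arcs of the flips, and whose ends are far in
height from the bases of the reductions and from the ends of the tube. Let
$\Delta$ be the corresponding shortcut, with boundary $I\cup\beta$. We join each
$y_i$ to the states of $G_\Delta$.

If $y_i$ comes from a flip, its face still contains $\beta$. An innermost fold
under $\beta$ gives a reduction from $y_i$ to an iterated stabilization of
$G_\Delta$, or to $G_\Delta$ itself. If $y_i$ comes from a site $\tau$, its
bypass misses the interior of $\Delta$. If its base lies outside $I$, then
$G_\tau$ and $G_\Delta$ have a common destabilization. If its base lies inside
$I$, the union of $\Delta$ and the bypass is, after smoothing, a shortcut from
$G_\tau$ to $G_\Delta$. In all cases (F1) and (F3) give the required path.
\end{proof}

\subsection{States with few sites}

\begin{proposition}\label{prop:tori}
Fix a skeleton and constants $C$, $\Lambda$. There is a constant $C'$ such that,
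for every state with at most $C$ sites, one can find a closed surface
$F\subset V\setminus V_0$, possibly empty, with the following properties.
\begin{itemize}
\item[(i)] $F$ is transverse to the edges, and meets the balls in disks and the
faces in arcs. Each of these arcs is parallel to at least $\Lambda$ dividing
arcs with ends on the same sides.
\item[(ii)] For any two sides of a face, distinct or not, the number of arcs of
$F$ joining them differs from the number of dividing arcs joining them by at
most $C'$.
\item[(iii)] Each component of $F$ has Euler characteristic zero.
\end{itemize}
\end{proposition}

\begin{proof}
A \emph{band} is a maximal family of parallel dividing arcs which join
consecutive points of one side to consecutive points of a side. Each face has
boundedly many innermost dividing arcs. So there are boundedly many bands, and
boundedly many arcs outside them. Here the bounds depend only on $C$ and the
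skeleton.

\smallskip\noindent\emph{Spirals.}
Fix a vertical segment in each wedge. Call one of its crossing points with
$\Gamma$ \emph{bad} if its height is within $10\pi$ of a site, of the first or
last arc of a band, or of an end of the tube. Bad points cut the segments into
boundedly many \emph{runs}, and cut the curves $\Gamma$ into boundedly many
arcs. Let $\gamma$ be one of these arcs.

Apply Lemma~\ref{lem:sphere}(a) to a run extended by a few points. It shows that
two successive visits of $\gamma$ to this run occur two points apart and in the
same direction. Strands which are two points apart remain so as long as they
meet no bad point. Hence $\gamma$, if it is long, goes periodically through a
cycle of distinct runs and advances by two points at each turn. Together with
the strand between its turns, it fills an annulus in which $\Gamma$ is the model
double helix. We get boundedly many disjoint annuli of this kind, which we call
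\emph{spirals}. They contain all but boundedly many crossing points.

\smallskip\noindent\emph{The surface.}
Subdivide the edges at the heights of the bad points, and at the ends of the
intervals along which spirals cross wedges. Let $\pi w_1,\dots,\pi w_r$ be the
lengths of the resulting segments. For each spiral, the sum of the $w_i$ over
one of its intervals is independent of the interval, up to a bounded error.
Choose $\Lambda'$ much larger than $\Lambda$ and than all the bounds so far, and
call a segment \emph{short} if $w_i\le\Lambda'$.

These approximate equalities, together with $w_i\ge0$ for all $i$ and
$w_i\le\Lambda'$ for short segments, define a rational polyhedron. Only finitely
many polyhedra arise, and each is the sum of a bounded set and of its recession
cone. So $w$ is at bounded distance from a nonnegative integer vector $u$ which
vanishes on short segments and satisfies the equalities exactly.

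Put $u_i$ points in the middle of the $i$-th segment. In each wedge, such a
point lies in a spiral. All intervals of a spiral receive the same number of
points, and we join these points by disjoint circles parallel to the core of the
spiral. In a band, the arcs drawn from the two sides of the face both join the
points in order, so they can be taken to coincide. Filling the circles with
disjoint disks in the balls gives a surface $F$ which satisfies (i) and (ii).

\smallskip\noindent\emph{The Euler characteristic.}
Orient the boundary of a disk of $F$, and measure heights along it in the
positive direction. A band identifies its two ends isometrically. If an arc of
the boundary goes from $z$ to $z'$, let its \emph{slope} $s$ be the signed
distance from the image of $z$ to $z'$. Follow the boundary of the disk and a
strand of $\Gamma$ once around the spiral. Their vertical distance changes by
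$\pi-\alpha$ in a wedge of angle $\alpha$, by $-s$ along an arc, and by $2\pi$
in total. Thus
\[ \sum(\pi-\alpha)-\sum s=2\pi. \]
The slope of an arc does not depend on the direction of travel, because the
positive direction is reversed with it. It changes sign with the orientation of
the face. So the slopes cancel when we sum over all the disks of a component of
$F$.

Suppose that this component has $v$ points on the edges, $a$ arcs and $d$ disks.
Its disks have $2a$ corners in all, and the angles around each point add up to
$2\pi$. We get $2\pi a-2\pi v=2\pi d$, that is, $v-a+d=0$.
\end{proof}

\section{Stabilizations of Legendrian links}\label{sec:links}

We now describe links which the tori of Proposition~\ref{prop:tori} cannot
cross. Let $V_1\subset V$ be either empty or a standard neighborhood of a
Legendrian knot. The second case is needed only for cables, in
Section~\ref{sec:examples}.

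\begin{definition}
Let $L$ be a link in $V\setminus V_1$, and let $\Sigma$ be a compact orientable
surface properly embedded in the exterior of $L\cup V_1$. Assume that $\Sigma$
has no closed component and no disk component, and that it meets the torus
around each component of $L$ in a nonempty family of essential non-meridional
curves. We call $(L,\Sigma)$ a \emph{wall} if the following holds. Whenever a
torus $F\subset V\setminus V_1$ meets the neighborhood of $L$ in a nonempty
family of meridian disks, whose boundaries cross $\del\Sigma$ minimally, and $F$
is transverse to $\Sigma$, the intersection $F\cap\Sigma$ contains a circle
which is contractible in $\Sigma$ or an arc which is boundary-parallel in
$\Sigma$.
\end{definition}

We attach a skeleton to a wall. The neighborhood of each component $L_i$ is a
model tube closed up by a rotation, in which $\Sigma$ extends as a union of
radial half-planes. A segment of it goes into $V_0$, and the rest is a tube of
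the skeleton. We write $n_i$ for the corresponding coordinate of $t$, and call
$n=\sum n_i$ the \emph{level}. We also put $V_1$ into $V_0$.

Next we cut each component of $\Sigma$ into a disk along arcs $a_j$. Their
\emph{feet} lie in $V_0$, and the feet on a given circle of $\del\Sigma$ are
consecutive, in a single passage of this circle through $V_0$. These arcs are
edges and these disks are faces. We let the tube of $a_j$ begin and end just
beyond tangency points of $\Sigma$ with $\xi$, and we arrange that no dividing
curve crosses $a_j$ outside its tube. Then every innermost fold of $\Sigma$
along $a_j$ gives a site. Finally we add tunnels and faces in the complement of
$\Sigma$, so that the remaining pieces are balls. In each state $\Sigma$ is a
convex surface.

A \emph{realization} of $L$ is a diffeomorphism $f$ such that $f^*\xi$ is the
above structure on $V_1$ and near $L$, for some $n_i\ge0$. Legendrian
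approximation of the other edges extends it to a state.

\begin{proposition}\label{prop:links}
For each wall there is an integer $n_0$ with the following properties.
\begin{itemize}
\item[(a)] Every realization of $L$ is an iterated stabilization of one of level
at most $n_0$.
\item[(b)] Let $n\ge n_0$. If two realizations of level at most $n$ are smoothly
isotopic relative to $V_1$, then their Legendrian links are joined by a sequence
of stabilizations and destabilizations along which all $n_i$ are nonnegative and
the level is at most $n$.
\end{itemize}
\end{proposition}

The proof needs one more kind of move, since a destabilization of $L$ may run
through $V_0$. In this section we order states lexicographically: first by
level, then by the sum of the other coordinates of $t$. A \emph{state of} a
Legendrian link is any state whose link is Legendrian isotopic to it, with the
same $n_i$.

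Suppose that $\Sigma$ has an innermost boundary-parallel dividing arc at a
component $L_i$ with $n_i\ge1$, and that this arc forms no bigon with the $a_j$.
It determines a destabilization $L'$ of the link. A \emph{jump} goes from the
given state to any state of $L'$. The half-disk of a jump meets the $a_j$ only
between a foot and the first dividing curve, so it involves boundedly many
heights. We record two facts.

\begin{itemize}
\item[(J1)] If $L''$ is an iterated destabilization of $L'$ with all
$n_i\ge0$, then each state of $L'$ is joined to some state of $L''$ without
exceeding the level of $L'$. Indeed we can slide each bypass along the link
until its base lies in the tube. We then move the other edges off it, using
(F2).

\item[(J2)] If $L'$ has large level $n'$, then any two of its states are joined
without exceeding level $n'+1$. Indeed we can stabilize $L'$ inside a long tube,
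and choose $\Sigma$ so that it contains the destabilizing half-disk as a fold.
The resulting state jumps to all states of $L'$.
\end{itemize}

\begin{lemma}\label{lem:peakjump}
There is a constant $C$ with the following property. Let $x$ be a state with
more than $C$ sites, or more than $C$ folds along edges outside $L$, or more
than $C$ boundary-parallel dividing arcs on $\Sigma$. Then $x$ has a reduction
or a jump. If $y_1,y_2$ are obtained from $x$ by a flip, a reduction or a jump,
they are joined by a path whose interior vertices are lower than $x$.
\end{lemma}

\begin{proof}
In the first two cases we follow the proof of Proposition~\ref{prop:peak}. We
only have to treat a jump, say to a state $y_i$ of $L'$. Choose the site
$\rho_i$, or the shortcut $\Delta$, with base away from the half-disk of the
jump. This half-disk then survives in a state $z$ of the reduced graph. If the
reduced edge is not in $L$, then $z$ jumps to $y_i$. Otherwise $z$ jumps to all
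states of a destabilization of $L'$, and (J1) joins $y_i$ to one of them.

In the remaining case we may assume that the sites, and the folds along the
$a_j$, are bounded in number. An innermost boundary-parallel arc of $\Sigma$
either is a fold along $L$, or contains a fold along some $a_j$, or passes next
to $V_0$. So there are boundedly many innermost arcs. Consider a component $L_i$
which carries the most boundary-parallel arcs. If $C$ is large, we find there a
long chain of nested arcs whose half-disks have bases much shorter than $L_i$.

Choose an arc $\beta$ of this chain which is not innermost and is not touched by
the two moves, and whose ends are far in height from their bases. A Legendrian
arc parallel to $\beta$ bounds a half-disk $\Delta\subset\Sigma$. Pushing the
link across $\Delta$ gives a link $L_\beta$ whose level is lower by at least
$2$. By (J2), all states of $L_\beta$ are joined below $x$. It remains to join
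each $y_i$ to one of them.

Suppose that the move destabilizes the link, to $L'$ say. Its base lies inside
or outside that of $\Delta$. Its half-disk either lies in $\Delta$ or misses the
interior of $\Delta$. As in Proposition~\ref{prop:peak}, either $L'$ is an
iterated stabilization of $L_\beta$, or the two links have a common
destabilization. We conclude by (J1) and (J2).

Suppose now that the move does not change the link. Then $\beta$ and its
Legendrian parallel survive in $y_i$, after some flips if the move is a
reduction. As long as the half-disk under $\beta$ contains a fold along some
$a_j$, we reduce along an innermost one. This is an isotopy of $a_j$ inside
$\Sigma$, and leaves the dividing set of $\Sigma$ unchanged. Once no such fold
is left, an innermost arc under $\beta$ gives a jump to an iterated
stabilization of $L_\beta$, and we conclude by (J1). The same procedure, applied
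to $x$, shows that $x$ has a reduction or a jump.
\end{proof}

\begin{lemma}\label{lem:level}
The states to which Lemma~\ref{lem:peakjump} does not apply have bounded level.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:tori} with $\Lambda$ much larger than $C$. If the
level is large, some component $F$ of the surface meets $L$. We may assume that
it is a torus, since a Klein bottle can be replaced by the boundary of its
neighborhood. By (i), the intersection $F\cap\Sigma$ forms no bigon with the
$a_j$. Its circles cross the $a_j$, so they are not contractible. Since we have
a wall, $F\cap\Sigma$ contains a boundary-parallel arc $\delta$.

The half-disk under $\delta$ contains either none or all of the feet on its
boundary circle. In the first case $\delta$ lies in a single face, and (i) gives
$\Lambda$ boundary-parallel dividing arcs.

In the second case $\delta$ goes around the feet and crosses the adjacent end of
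an $a_j$ once at each of them. At each corner of the face which $\delta$ cuts
off, at least $\Lambda$ dividing arcs run the same way. The points of $a_j$
between a foot and these arcs also belong to such corner arcs, except for
boundedly many which belong to folds or to arcs ending in $V_0$. So all but
boundedly many of the first $\Lambda/2$ strands follow $\delta$ all around the
feet, and they are boundary-parallel. In both cases there are more than $C$
boundary-parallel dividing arcs, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:links}]
Let $n_0$ be the bound in Lemma~\ref{lem:level}. For (a), extend the realization
to a state, and apply reductions and jumps as long as possible.

For (b), extend both realizations to states. The set $V_0\setminus V_1$ is a
union of Darboux balls. Since $\pi_1U(1)\to\pi_1SO(3)$ is onto, the smooth
isotopy can be deformed into one which is contact on these balls. After
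composing with a contact isotopy, we can apply (F2) and (F1). So the two states
are joined by a path.

To a path associate the list of the complexities of its vertices, in decreasing
order. These lists are well ordered lexicographically, and we choose a path
whose list is minimal. If a highest vertex had level above $n$, it would be an
interior vertex, and Lemmas~\ref{lem:peakjump} and \ref{lem:level} would give a
path with a smaller list. So the level stays at most $n$. Each step of the path
preserves, stabilizes or destabilizes the link.
\end{proof}

\section{Complements of hyperbolic knots}\label{sec:hyperbolic}

We call a Legendrian knot $K$ \emph{uniform} if there is a constant $N$ with the
following property. For every contactomorphism $\varphi$ which is smoothly
isotopic to the identity, $K$ and $\varphi(K)$ are joined by a sequence of
stabilizations and destabilizations along which the twisting stays within $N$ of
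that of $K$.

\begin{theorem}\label{thm:criterion}
Let $V$ be closed and hyperbolic, let $\xi$ be tight, and let $K$ be a
Legendrian knot with hyperbolic complement. Then $\pi_0\D(V;\xi)$ is finitely
generated if and only if $K$ is uniform.
\end{theorem}

The exterior $E$ of $K$ has a finite mapping class group. So every diffeomorphism
of $V$ which preserves $K$ and the orientations also preserves the framings of
$K$, and twisting is well defined for knots isotopic to $K$. One implication is
now easy. If the kernel of $\pi_0\D(V;\xi)\to\pi_0\D(V)$ is finitely generated,
choose a sequence for each generator, by (F2), and concatenate translates of
these sequences. The rest of the section proves the converse.

\subsection{Truncations}

Decompose $E$ into convex ideal polyhedra \cite{EP}. This gives a skeleton in
which $V_0$ is a standard neighborhood of the knot. We add to $V_0$ a segment of
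model tube of length $4\pi$ at each end of each edge, which we call a
\emph{margin}. We fix one contact structure on $V_0$ for each of the $2N+1$
values of the twisting. All constants below are common to these finitely many
skeleta. Each face is a truncated ideal polygon, and we call its truncated
vertices \emph{tips}. A \emph{tip arc} is a dividing arc which joins the two
sides adjacent to a tip.

\begin{lemma}\label{lem:tips}
In a state with at most $C$ sites and at most $C$ folds, the number of dividing
arcs which are not tip arcs is bounded in terms of $C$. So is the difference
between the numbers of tip arcs at any two tips.
\end{lemma}

\begin{proof}
We use the angle argument of Casson and Lackenby \cite{Lac}. Take the surface
$F$ of Proposition~\ref{prop:tori}, with $\Lambda>C$. None of its arcs has both
ends on the same side. So the boundary of each of its disks is a closed path
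without backtracking in the dual graph of a polyhedron. By \cite{Riv}, the
exterior dihedral angles along such a path add up to at least $2\pi$, with
equality only for the link of an ideal vertex. The sum of the excesses over all
disks is $-2\pi\chi(F)=0$. Hence $F$ consists of parallel copies of the
peripheral torus, and we conclude by (ii).
\end{proof}

The edges of such a state can be arbitrarily long. We shall discard the part
which lies near the knot.

A \emph{truncation} of a state is a family of disjoint arcs in the faces, one
cutting off each tip. Each arc joins tangency points of the two adjacent sides,
possibly in the margins, and crosses the dividing set transversely at least
once. We make these arcs Legendrian by a convex isotopy. Let $\Theta$ be their
union with the smallest segment of each edge which contains their endpoints. The
\emph{complexity} of $\Theta$ is the total length of these segments plus the
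number of crossings of the arcs with the dividing sets. The exterior of $\Theta$
is a handlebody, since the truncated faces and the cusp cross-sections of the
polyhedra cut it into balls and a solid torus.

Let $\T_B$ be the following graph. Its vertices are the contact isotopy classes
of labelled Legendrian graphs $\Theta$ of complexity at most $B$. Two vertices
are joined if one is a stabilization of the other. They are also joined if they
come from the same state and one lies in the truncated $2$-complex bounded by
the other.

\begin{lemma}\label{lem:T}
The stabilizer in $\pi_0\D(V;\xi)$ of each component of $\T_B$ is finitely
generated.
\end{lemma}

\begin{proof}
A truncated $2$-complex of complexity at most $B$ has finitely many possible
dividing sets. These determine the contact structure near it, and its exterior
is a handlebody. By Lemma~\ref{lem:handlebody}(b), such complexes fall into
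finitely many orbits. Up to contact isotopy, each of them contains finitely many
truncations of complexity at most $B$, and each truncation has finitely many
stabilizations. So $\T_B$ has finitely many orbits of vertices and edges. A
class which fixes a vertex has a representative which is the identity near
$\Theta$. Hence vertex stabilizers are finitely generated, by
Lemma~\ref{lem:handlebody}(c).
\end{proof}

\begin{lemma}\label{lem:poor}
Let $x$ be a state with at most $C$ sites and at most $C$ folds.
\begin{itemize}
\item[(a)] It has a truncation whose complexity is bounded in terms of $C$.
\item[(b)] Its truncations of complexity at most $B$ lie in one component of
$\T_{B'}$, where $B'$ depends only on $B$ and $C$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), cut next to the last tip arc of each tip, and use
Lemma~\ref{lem:tips}. For (b), note that the endpoints of a truncation of
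complexity at most $B$ are at bounded distance from these last arcs. Otherwise
one of its arcs would cross many tip arcs of a neighboring tip. Given two such
truncations, cut off each tip along the boundary of the region which both of
them remove. This gives a third truncation of bounded complexity, adjacent to
both.
\end{proof}

\subsection{Controlled descent}

A move is \emph{compatible} with a truncation if it leaves the truncating arcs
untouched. For a reduction, this means that its base contains none of their
endpoints. We can then choose the new state so that it contains the same arcs.
The graph $\Theta$ is unchanged or destabilized, and its complexity does not
increase. To \emph{exhaust} a truncation is to perform compatible reductions as
long as possible.

A long sequence of reductions may create many folds. The next lemma shows that
one can nevertheless keep a truncation of bounded complexity all along.

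\begin{lemma}\label{lem:descent}
For every $B$ there is a $B'$ with the following property. Let a state have a
truncation $\Theta$ of complexity at most $B$. Then some sequence of reductions
leads to a state with no site, which has a truncation in the component of
$\Theta$ in $\T_{B'}$.
\end{lemma}

\begin{proof}
We call a bound \emph{universal} if it does not depend on $B$. First exhaust
$\Theta$. Every site is now next to an endpoint of a truncating arc, so there
are boundedly many sites and innermost folds. In a long chain of nested folds,
all but boundedly many surround an endpoint of a truncating arc of their own
face, and so cross this arc. The number of folds is therefore bounded in terms
of $B$, and Lemma~\ref{lem:tips} applies. In particular all sites are at bounded
distance from the last tip arcs.

Let $r$ be the smallest number of tip arcs at a tip, minus a large constant
depending on $B$. If this number is negative we set $r=0$. There is no site
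among the first $r$ dividing points from any end of an edge, nor next to them.
So the number of folds among these points has a universal bound. The same is
true for the arcs which end in $V_0$. Hence the tip arc starting at the $i$-th
point of a side, for $i\le r$, ends at the $(i+j)$-th point of the next side,
with a universal bound on $|j|$.

Let $\Theta'$ be a truncation with its endpoints next to the $r$-th points, or
in the margins if $r=0$. By the previous paragraph, we can choose it so that its
number of crossings with the dividing sets has a universal bound. Its complexity
is bounded in terms of $B$, and Lemma~\ref{lem:poor}(b) joins it to $\Theta$.
All remaining sites are compatible with $\Theta'$.

Now exhaust $\Theta'$. At each end of each edge, its endpoints lie within $2\pi$
of each other. So the argument of the first paragraph gives universal bounds on
the numbers of sites and folds. By Lemma~\ref{lem:poor}, the new state has a
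truncation of universally bounded complexity, and this truncation is joined to
$\Theta'$.

We repeat the process with this truncation. The constants do not grow after the
first round. Each round performs at least one reduction, unless no site is left.
So the process ends.
\end{proof}

The next argument is a form of Newman's diamond lemma.

\begin{proposition}\label{prop:mu}
There are constants $B_1\le B$ and an equivariant map $\mu$ from states to
components of $\T_B$ with the following properties. The map $\mu$ is invariant
under flips and reductions. If a state $x$ has a truncation of complexity at
most $B_1$, this truncation lies in $\mu(x)$. Every state with no site has such
a truncation.
\end{proposition}

\begin{proof}
Let $C$ be the constant of Proposition~\ref{prop:peak}. Call a state
\emph{poor} if it has at most $C$ sites and at most $C$ folds. We take $C$ large
enough for states with no site to be poor. Given a poor state and a move, we can
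push the truncation of Lemma~\ref{lem:poor}(a) off the base or the attaching arc
of the move, at a bounded cost. So there is a $B_1$ such that each poor state
has a truncation of complexity at most $B_1$, which can be chosen compatible
with any given move. Let $B_2\ge B_1$ be given by Lemma~\ref{lem:descent} for
$B_1$, and let $B\ge B_2$ be given by Lemma~\ref{lem:poor}(b) for $B_2$ and $C$.

We define $\mu$ by induction on $\sum t_e$, and prove invariance at the same
time. If $x$ has no site, let $\mu(x)$ be the component which contains its
truncations of complexity at most $B_2$. Otherwise set $\mu(x)=\mu(y)$, where
$y$ is a reduction of $x$. For the states already treated,
Lemma~\ref{lem:descent} shows that $\mu$ contains every truncation of complexity
at most $B_1$.

If $x$ is not poor, $\mu(y)$ is independent of $y$ by
Proposition~\ref{prop:peak}. If $x$ is poor, choose a truncation of complexity
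at most $B_1$ compatible with the reduction. It passes to a state of the reduced
graph. So $\mu(y)$ is the component of this truncation, and it is independent of
$y$ by Lemma~\ref{lem:poor}(b).

Finally let $x$ and $x'$ differ by a flip. If one of them is not poor,
Proposition~\ref{prop:peak} gives $\mu(x)=\mu(x')$. If both are poor, they share
a truncation of complexity at most $B_1$, and the same equality holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Assume that $K$ is uniform. Let $K'$ be a Legendrian knot which is smoothly
isotopic to $K$, with twisting within $N$ of that of $K$. Let $M(K')$ be the set
of values of $\mu$ on the states whose knot is $K'$. By (F1) and (F2), the value
$\mu(f)$ depends only on the smooth isotopy class of $f$ relative to $V_0$. Each
such class contains a state with no site, and hence a state with a truncation
$\Theta$ of complexity at most $B_1$.

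Suppose that we modify this state inside the neighborhood of the knot, either by
stabilizing the knot or by a Dehn twist along a peripheral torus. We then shrink
the neighborhood, and extend the edges and the faces across the collar. The
graph $\Theta$ is still a truncation of the new state, so $\mu$ does not change.

This has two consequences. First, the peripheral twists generate a subgroup of
finite index in $\pi_0\D(E,\del E)$, so the set $M(K')$ is finite. Second, this
set does not change when $K'$ is stabilized within the allowed range.

Since $K$ is uniform, we get $\varphi M(K)=M(\varphi K)=M(K)$ for every
$\varphi$ in the kernel of $\pi_0\D(V;\xi)\to\pi_0\D(V)$. This kernel has finite
index, so the stabilizer of an element of $M(K)$ has finite index in
$\pi_0\D(V;\xi)$. It is finitely generated by Lemma~\ref{lem:T}, and so is the
whole group.
\end{proof}

\section{Examples of walls}\label{sec:examples}

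\subsection{Haken manifolds}

\begin{lemma}\label{lem:haken}
In case (a) of the Main Theorem, $V$ contains a wall $(L,\Sigma)$ such that $L$
consists of essential curves on a closed incompressible surface.
\end{lemma}

\begin{proof}
Remove an open neighborhood of the given surface, and let $X$ be a component of
the result which is not an interval bundle. We choose an orientable,
incompressible and boundary-incompressible surface $\Sigma_0\subset X$ with
nonempty boundary, such that every essential annulus of $X$ can be isotoped off
$\Sigma_0$. If $X$ has no essential annulus, any such surface will do. Otherwise
we take an annulus in the frontier of the characteristic submanifold \cite{JS}.
This frontier is not empty because $X$ is not an interval bundle. Let
$L=\del\Sigma_0$, and let $\Sigma$ be the part of $\del X\cup\Sigma_0$ outside a
neighborhood of $L$.

Suppose that a torus $F$ violates the definition of a wall. The curves of
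$F\cap\del X$ form no bigon with $L$, and those which miss $L$ are not
contractible. So all of them are essential, and in minimal position with respect
to $L$. As $\del X$ is incompressible in $V$, they cut $F$ into annuli.

One of these annuli lies in $X$ and meets $L$. It meets $\Sigma_0$ in an arc
which is essential in $\Sigma_0$, and so cannot be homotoped into $\del X$. This
annulus is therefore essential, and its boundary can be isotoped off $L$. This
contradicts minimal position.
\end{proof}

\begin{lemma}\label{lem:cable}
Let $c$ be an essential simple curve on a closed orientable incompressible
surface $S$ in a closed hyperbolic manifold $V$. Then either $c$ has hyperbolic
complement, or $c$ is a cable of a knot $K$ with hyperbolic complement. In the
second case $K$ is unique up to isotopy in $V\setminus c$.
\end{lemma}

\begin{proof}
The exterior of $c$ is irreducible and is not Seifert fibered. By \cite{Thu82},
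it is hyperbolic unless it contains an essential torus $T$. We isotope such a
torus so that it meets $S$ in curves which are essential in both surfaces. There
is at least one curve, since otherwise $T$ would be incompressible in $V$. So
$T$ does not lie in a ball, and it bounds a solid torus $W$ containing $c$.

The component of $S\cap W$ which contains $c$ is an incompressible annulus,
hence it is boundary-parallel in $W$. So $c$ is a cable of the core $K$ of $W$.
This holds for every essential torus, and cable spaces are atoroidal. Hence the
exterior of $K$ is atoroidal, and so hyperbolic. The torus $T$ is then the only
torus of the JSJ decomposition of $V\setminus c$, which gives uniqueness.
\end{proof}

\subsection{Dehn fillings}

The following count goes back to Gordon and Litherland \cite{GL}. We give it
because our torus is not assumed to be incompressible in $E$.

\begin{lemma}\label{lem:filling}
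Let $E$ be the compact core of a one-cusped hyperbolic manifold. In all but
finitely many Dehn fillings of $E$, the core $K$ of the filling is the link of a
wall.
\end{lemma}

\begin{proof}
The manifold $E$ contains two connected orientable essential surfaces with
distinct boundary slopes \cite[Chapter~1]{CGLS}. Only finitely many slopes are
at bounded distance from both. So we may assume that the boundary of one of
these surfaces, $\Sigma$, meets the meridian of $K$ in $p$ points, where $p>6r$
and $r=6|\chi(\Sigma)|$.

Suppose that a torus $F$ violates the definition of a wall, and meets $K$ in $k$
points. The arcs of $F\cap\Sigma$ form a graph on $F$ with $k$ vertices of
valence $p$. A disk face of this graph contains no circle of $F\cap\Sigma$,
because $\Sigma$ is incompressible. It has at least two sides, because $\Sigma$
is boundary-incompressible.

Since $\chi(F)=0$, there are at least $pk/2-k$ disk faces. If no vertex had $r$
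consecutive bigons, at least $pk/r$ corners would belong to other faces. There
would then be at most $pk/2-pk/(6r)$ disk faces, which contradicts $p>6r$. So we
find $r+1$ parallel edges leaving one vertex.

A family of disjoint essential arcs in $\Sigma$ has at most $r$ classes of
parallel oriented arcs. So two of our edges are also parallel in $\Sigma$, with
the same orientation. The two rectangles between them, one in $F$ and one in
$\Sigma$, form a singular annulus in $E$ with an essential spanning arc. One of
its boundary loops consists of an arc of the meridian and an arc of
$\del\Sigma$. These curves cross minimally, so the loop is essential in
$\del E$. A hyperbolic manifold contains no such annulus.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Theorem~\ref{thm:criterion}, it is enough to find a uniform Legendrian knot
with hyperbolic complement. The statement about $\pi_1(\CS(V),\xi)$ then
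follows, since this group has finite index in $\pi_0\D(V;\xi)$.

Let $(L,\Sigma)$ be the wall given by Lemma~\ref{lem:haken} or
Lemma~\ref{lem:filling}, with $V_1$ empty, and let $f$ be a realization of $L$.
If a contactomorphism $\varphi$ is smoothly isotopic to the identity, then
$\varphi\circ f$ is a realization of the same level, smoothly isotopic to $f$.
By Proposition~\ref{prop:links}(b), each component $c$ of $f(L)$ is uniform.
This settles case (b), and also case (a) when $c$ has hyperbolic complement.

Otherwise $c$ is a cable of a knot $K$ as in Lemma~\ref{lem:cable}. Take for
$V_1$ a standard neighborhood of a Legendrian representative of $c$, and let $A$
be the cabling annulus which runs from $V_1$ to the neighborhood of $K$. Then
$(K,A)$ is a wall, because an arc of $A$ with both ends on the side of $K$ is
boundary-parallel. The sequences which show that $c$ is uniform involve finitely
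many values of the twisting. Let $n_0$ be a constant given by
Proposition~\ref{prop:links} which works for all of them.

By part (a) of that proposition, we can fix a realization $K_0$ of level at most
$n_0$ in the complement of $c$. Given $\varphi$, consider a sequence
$c=c_0,\dots,c_s=\varphi(c)$ with bounded twisting. In the same way, choose a
realization $K_i$ of level at most $n_0$ in the complement of each $c_i$, with
$K_s=\varphi(K_0)$.

One of $c_i$, $c_{i+1}$ is a stabilization of the other, and both $K_i$ and
$K_{i+1}$ lie in its complement. They are smoothly isotopic there by
Lemma~\ref{lem:cable}, and the cabling annulus identifies their framings. So
part (b) joins them by a sequence with bounded twisting. Hence $K_0$ is uniform.
\end{proof}

\begin{thebibliography}{CGLS87}

\bibitem[Ago13]{Ago} I.~Agol, \emph{The virtual Haken conjecture}, with an
appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. \textbf{18} (2013),
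1045--1087.

\bibitem[CGH09]{CGH} V.~Colin, E.~Giroux and K.~Honda, \emph{Finitude
homotopique et isotopique des structures de contact tendues}, Publ. Math. Inst.
Hautes \'Etudes Sci. \textbf{109} (2009), 245--293.

\bibitem[CGLS87]{CGLS} M.~Culler, C.~Gordon, J.~Luecke and P.~Shalen,
\emph{Dehn surgery on knots}, Ann. of Math. \textbf{125} (1987), 237--300.

\bibitem[Col97]{Col} V.~Colin, \emph{Chirurgies d'indice un et isotopies de
sph\`eres dans les vari\'et\'es de contact tendues}, C. R. Acad. Sci. Paris
S\'er. I Math. \textbf{324} (1997), 659--663.

\bibitem[DG09]{DG09} F.~Ding and H.~Geiges, \emph{Handle moves in contact
surgery diagrams}, J. Topol. \textbf{2} (2009), 105--122.

\bibitem[DG10]{DG10} F.~Ding and H.~Geiges, \emph{The diffeotopy group of
$S^1\times S^2$ via contact topology}, Compos. Math. \textbf{146} (2010),
1096--1112.

\bibitem[DP23]{DP} I.~Dynnikov and M.~Prasolov, \emph{An algorithm for comparing
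Legendrian knots}, preprint, 2023.

\bibitem[Eli92]{Eli} Y.~Eliashberg, \emph{Contact $3$-manifolds twenty years
since J.~Martinet's work}, Ann. Inst. Fourier \textbf{42} (1992), 165--192.

\bibitem[EM21]{EM} Y.~Eliashberg and N.~Mishachev, \emph{The space of tight
contact structures on $\mathbb{R}^3$ is contractible}, arXiv:2108.09452.

\bibitem[EP88]{EP} D.~Epstein and R.~Penner, \emph{Euclidean decompositions of
noncompact hyperbolic manifolds}, J. Differential Geom. \textbf{27} (1988),
67--80.

\bibitem[FM22]{FM} E.~Fern\'andez and J.~Mu\~noz-Ech\'aniz, \emph{Exotic Dehn
twists on sums of two contact $3$-manifolds}, arXiv:2211.16664.

\bibitem[FMP20]{FMP} E.~Fern\'andez, J.~Mart\'inez-Aguinaga and F.~Presas,
\emph{Spaces of tight contact structures in dimension $3$}, arXiv:2012.14948.

\bibitem[FT97]{FT} D.~Fuchs and S.~Tabachnikov, \emph{Invariants of Legendrian
and transverse knots in the standard contact space}, Topology \textbf{36}
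(1997), 1025--1053.

\bibitem[Gab01]{Gab} D.~Gabai, \emph{The Smale conjecture for hyperbolic
$3$-manifolds}, J. Differential Geom. \textbf{58} (2001), 113--149.

\bibitem[Gir91]{Gir91} E.~Giroux, \emph{Convexit\'e en topologie de contact},
Comment. Math. Helv. \textbf{66} (1991), 637--677.

\bibitem[GL84]{GL} C.~Gordon and R.~Litherland, \emph{Incompressible planar
surfaces in $3$-manifolds}, Topology Appl. \textbf{18} (1984), 121--144.

\bibitem[GM15]{GM} E.~Giroux and P.~Massot, \emph{On the contact mapping class
group of Legendrian circle bundles}, arXiv:1506.01162.

\bibitem[Hon00]{Hon00} K.~Honda, \emph{On the classification of tight contact
structures. I}, Geom. Topol. \textbf{4} (2000), 309--368.

\bibitem[Hon02]{Hon02} K.~Honda, \emph{Gluing tight contact structures}, Duke
Math. J. \textbf{115} (2002), 435--478.

\bibitem[JS79]{JS} W.~Jaco and P.~Shalen, \emph{Seifert fibered spaces in
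$3$-manifolds}, Mem. Amer. Math. Soc. \textbf{21} (1979), no.~220.

\bibitem[Kan97]{Kan} Y.~Kanda, \emph{The classification of tight contact
structures on the $3$-torus}, Comm. Anal. Geom. \textbf{5} (1997), 413--438.

\bibitem[Lac00]{Lac} M.~Lackenby, \emph{Word hyperbolic Dehn surgery}, Invent.
Math. \textbf{140} (2000), 243--282.

\bibitem[Min24]{Min} H.~Min, \emph{The contact mapping class group and rational
unknots in lens spaces}, Int. Math. Res. Not. (2024).

\bibitem[Riv96]{Riv} I.~Rivin, \emph{A characterization of ideal polyhedra in
hyperbolic $3$-space}, Ann. of Math. \textbf{143} (1996), 51--70.

\bibitem[Thu82]{Thu82} W.~Thurston, \emph{Three-dimensional manifolds, Kleinian
groups and hyperbolic geometry}, Bull. Amer. Math. Soc. \textbf{6} (1982),
357--381.

\bibitem[Thu86]{Thu86} W.~Thurston, \emph{A norm for the homology of
$3$-manifolds}, Mem. Amer. Math. Soc. \textbf{59} (1986), no.~339, 99--130.

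\end{thebibliography}

\end{document}
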